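# Arithmetic quantum unique ergodicity for hyperbolic manifolds of every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the quantum unique ergodicity conjecture of Rudnick and Sarnak for Hecke–Maass forms on congruence quotients of real hyperbolic $n$-space, compact or not, for every $n\ge4$. It was previously known for $n=2,3$. The new ingredients are three inequalities for eigenfunctions on the graph of self-dual $p$-adic lattices. They exclude scarring on totally geodesic submanifolds, give positive entropy, and exclude escape of mass. None of them requires a bound towards the Ramanujan conjecture.

## 1. Introduction

Rudnick and Sarnak [RS] conjectured that Laplace eigenfunctions on a compact negatively curved manifold equidistribute as the eigenvalue grows. The arithmetic case (AQUE) concerns Hecke eigenfunctions on congruence manifolds of finite volume.

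Chatzakos, Frot and Raulf [CFR] studied the refinement to shrinking balls on arithmetic hyperbolic $n$-manifolds. For $n\ge5$ they showed that it can fail at radius $t^{-\delta}$ for any $\delta>5/(n+1)$, where $t$ is the spectral parameter. In these dimensions equidistribution was unknown even on a fixed ball. The best previous results at fixed scale are as follows.

- For $n=2$, AQUE is due to Lindenstrauss [L], using [BL]. Soundararajan [So] excluded escape of mass.
- For $n=3$, it is due to Shem-Tov and Silberman [SS1]. Zaman [Z] excluded escape of mass.
- For a particular lattice with $n=4$, Shem-Tov and Silberman [SS2] showed that scarring can occur only on totally geodesic hypersurfaces. De Faveri and Shem-Tov excluded escape of mass on a congruence $4$-manifold [FS1] and proved AQUE for the sparse family of Pitale lifts [FS2]. They mention ongoing work with Marshall on general forms for $n=4$.
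- For $n\ge5$ we know of no case of AQUE. The large-dimensional problem is described in [SS2] as completely open.

### 1.1. Results

Fix $n\ge4$, and put $N=n+1$ and $G=\mathrm{SO}(n,1)^\circ$. Let $F\subset\mathbb R$ be a totally real number field. Let $\mathbf G$ be an $F$-form of $\mathrm{SO}_N$ or of its adjoint group, with $\mathbf G(\mathbb R)^\circ=G$, and compact at the other infinite places. For a compact open subgroup $K_f\subset\mathbf G(\mathbb A_f)$ put
$$\Gamma=\mathbf G(F)\cap G\cap K_f,\qquad X=\Gamma\backslash G,\qquad Y=\Gamma\backslash\mathbb H^n .$$
Torsion is allowed. Every arithmetic lattice in $G$ is commensurable with such a $\Gamma$.

The space $X$ is one component of an adelic quotient. For almost all finite places $v$ that split completely in a suitable number field, the spherical Hecke algebra of $\mathbf G(F_v)$ acts on functions on $X$ (see §2.2). Fix any such field, and let $\Sigma$ be the set of these places with any finite set removed.

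A *Hecke eigenfunction* is a joint eigenfunction of the Hecke algebras at $v\in\Sigma$. Hecke eigenforms in the usual sense have this property. A *Hecke–Maass form* is a Hecke eigenfunction in $L^2(Y)$ that is also a Laplace eigenfunction.

**Theorem 1.** *Let $\phi_j$ be $L^2$-normalized Hecke–Maass forms on $Y$ whose Laplace eigenvalues tend to infinity. Then*
$$|\phi_j|^2\,d\mathrm{vol}\longrightarrow \frac{d\mathrm{vol}}{\mathrm{vol}(Y)}$$
*weakly. Their microlocal lifts converge to the normalized Liouville measure.*

By a diagonal argument, equidistribution then holds on balls that shrink sufficiently slowly. We obtain no rate.

Fix $o\in\mathbb H^n$. Let $A$ be the group of translations along a geodesic through $o$, and let $M\cong\mathrm{SO}(n-1)$ be the pointwise stabilizer of that geodesic. Theorem 1 follows from the next two results.

**Theorem 2.** *Let $\phi_j\in L^2(X)$ be normalized Hecke eigenfunctions such that $|\phi_j|^2dx$ converges weak-$*$ to an $A$-invariant measure $\mu$. Then $\mu$ is a multiple of Haar measure.*

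**Theorem 3.** *Fix a cusp of $Y$, with its upper half-space height coordinate. For every $\epsilon>0$, the mass of a normalized Hecke–Maass cusp form above height $y\ge1$ is $O_\epsilon(y^{-1/2+\epsilon})$, uniformly in the form.*

*Deduction of Theorem 1.* We use the main theorem of Silberman and Venkatesh [SV1], whose non-degeneracy hypothesis is automatic in rank one. It says that every subsequential limit of the microlocal lifts is an $A$-invariant measure of the form in Theorem 2, and that this measure projects to the corresponding limit on $Y$. It is therefore a multiple of Haar measure. An $L^2$ eigenfunction with eigenvalue at least $(n-1)^2/4$ is cuspidal, so Theorem 3 shows that the total mass is one. ∎

### 1.2. Method

We follow Lindenstrauss's strategy and use the measure classification of Einsiedler and Lindenstrauss [EL]. The obstacle has been that subgroups such as $\mathrm{SO}_{N-1}$, and $\mathrm{SO}_{N-2}$ for large $N$, are too large for the usual amplifiers [Ma, SS2]. The part of a Hecke operator that moves along such a subgroup has very large norm. We eliminate that part rather than estimate it.

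For totally geodesic submanifolds (§3) and cusps (§7), we show that the large part has *bounded commutator* with the operator that moves transversally. This allows a discrete version of the positive commutator arguments of spectral theory.

For entropy (§§4–5), we compare two local zeta functions whose functional equations have different centres. This gives a pointwise inequality that involves no motion along the large subgroup.

## 2. Self-dual lattices

Implied constants never depend on the eigenfunction or on the place $v$.

### 2.1. Local facts

Let $k$ be a $p$-adic field with integers $\mathcal O$, uniformizer $\varpi$ and odd residue cardinality $q$. For a quadratic space $V$ over $k$, let $\mathcal L(V)$ be its set of self-dual lattices, assumed nonempty. Any two of them can be written as orthogonal sums
$$L=\bigoplus_i(\mathcal Oe_i+\mathcal Of_i)\oplus L_*,\qquad L'=\bigoplus_i(\varpi^{-\lambda_i}\mathcal Oe_i+\varpi^{\lambda_i}\mathcal Of_i)\oplus L_*,$$
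with hyperbolic pairs $e_i,f_i$ and $\lambda_1\ge\lambda_2\ge\dots>0$. Call $\lambda$ the *type* of the pair. Put $d(L,L')=\sum\lambda_i$, which is the length of $L/(L\cap L')$.

Let $T_\lambda$ be summation over the lattices of type $\lambda$ relative to a given one. These symmetric operators span a commutative algebra $\mathcal H(V)$.

Lattices at distance one are *neighbours*. We use the following standard facts.

- The neighbours $L'$ of $L$ correspond bijectively to the isotropic lines $\ell\subset L/\varpi L$, where $\ell$ is the image of $\varpi L'$.
- The neighbours along distinct lines $\ell,\ell'$ form a pair of type $(1,1)$ if $\ell\perp\ell'$, and of type $(2)$ otherwise.
- A pair of type $(2)$ has one common neighbour. A pair of type $(1,1)$ has $q+1$, along the lines in the span of $e_1,e_2$.

Now let $V$ be split of dimension $N\ge5$, and put
$$\Delta=q^{N-2},\qquad T=\Delta^{-1/2}T_{(1)}.$$
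There are $O(q^{\sum\lambda_i(N-2i)})$ lattices of type $\lambda$ relative to $L$. Hence there are $O(\Delta^j)$ at distance $j$, uniformly in $j$. A hyperplane of $L/\varpi L$ contains $O(q^{N-3})$ isotropic lines.

**Lemma 2.1.** *Define a matrix indexed by the isotropic lines of $L/\varpi L$ by*
$$\Psi(\ell,\ell')=q\,\mathbf 1_{\ell\perp\ell'}-1 .$$
*Then $\|\Psi\|\le q^{N/2}$. For any nonzero $u\in L/\varpi L$, the block with $\ell\perp u$ and $\ell'\not\perp u$ has norm at most $2q^{(N-1)/2}$.*

*Proof.* The orthogonality graph on isotropic lines is strongly regular, with known spectrum [BV, Ch. 2]. It gives the following eigenvalues for $\Psi$:
$$\pm q^m,\ -1\quad(N=2m+1);\qquad q^m,\ -q^{m-1},\ q^m-q^{m-1}-1\quad(N=2m).$$
This proves the first bound, and also the second when $N$ is odd.

Suppose $N=2m$ and $u$ is anisotropic. The matrix $\Psi+q^{m-1}I$ is positive semidefinite, of norm at most $2q^m$. Its diagonal block indexed by $\ell\perp u$ has norm at most $2q^{m-1}$, by the odd case applied to $u^\perp$. So its off-diagonal block has squared norm at most $4q^{2m-1}$.

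Suppose $u$ is isotropic, and complete it to a hyperbolic pair $u,u'$. The columns are the lines spanned by $u'+b-\frac12\langle b,b\rangle u$, with $b\in\{u,u'\}^\perp$. Apart from the line of $u$, the rows are spanned by $w+su$. Here $s\in\mathbb F_q$, and $w$ runs over chosen generators of the isotropic lines of $\{u,u'\}^\perp$. The entry is
$$\sum_{t\ne0}\psi\big(t(s+\langle w,b\rangle)\big),$$
for a nontrivial additive character $\psi$. By orthogonality in $s$ and Parseval's identity, the image of a vector $f(b)$ has squared norm
$$|\hat f(0)|^2+q\sum_{w}\sum_{t\ne0}|\hat f(tw)|^2\le q^{N-1}\|f\|^2.\qquad∎$$

### 2.2. Global set-up

Choose a number field $F'\subset\mathbb C$ containing $F$, a split quadratic space $V$ over $F'$, and an isogeny $\mathrm{SO}(V)\to\mathbf G_{F'}$ for which $V\otimes\mathbb C$ is the standard representation of $G$.

Shrinking $\Sigma$ only weakens our hypotheses. We may therefore assume that each $v\in\Sigma$ splits completely in $F'$, and we fix an embedding $F'\to F_v$. We may also assume that $q_v$ is large, and that $K_f$ has as a direct factor the stabilizer $K_v$ of a lattice $L_{0,v}\in\mathcal L_v:=\mathcal L(V_v)$, where the $L_{0,v}$ come from one global lattice.

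By strong approximation, $(\mathbf G(F)\cap G)K_f$ is a normal subgroup of $\mathbf G(\mathbb A_f)$ with finite abelian quotient. By class field theory it contains $\mathbf G(F_v)$ for almost all $v$ that split completely in a suitable field. This is the condition imposed on $\Sigma$ in §1.1. By the prime ideal theorem,
$$\#\{v\in\Sigma: Q\le q_v\le2Q\}\gg Q/\log Q\qquad(Q\text{ large}).$$

Let $G_v\subset\mathbf G(F_v)$ consist of the elements represented by similitudes of $V_v$ with unit multiplier. It has index at most two and acts transitively on $\mathcal L_v$. Put
$$\mathcal L={\prod_{v\in\Sigma}}'\mathcal L_v,\qquad \Lambda=\mathbf G(F)\cap G\cap\Big(K_f\cdot{\prod_{v\in\Sigma}}'G_v\Big).$$
Then $\Lambda$ acts transitively on $\mathcal L$, and the stabilizer of $L_0=(L_{0,v})$ is $\Gamma$. Thus
$$X=\Lambda\backslash(G\times\mathcal L).$$
A Hecke eigenfunction is a function $\phi(g,L)$ which, in each variable $L_v$, is an eigenfunction of $\mathcal H(V_v)$. The eigenvalues of the $T_\lambda$ are real.

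For a subgroup $\Lambda'\subset\Lambda$ we use the cover $Z=\Lambda'\backslash(G\times\mathcal L)$ of $X$. Unfolding gives, for every $\Lambda'$-invariant function $h\ge0$,
$$\int_Z\sum_{L'}h(g,L,L')=\int_Z\sum_{L'}h(g,L',L).\tag{2.1}$$
A bounded $\Lambda'$-invariant kernel of finite range on $\mathcal L_v$ therefore acts on $L^2(Z)$, and its adjoint has the conjugate transposed kernel. Norms of such operators are always taken on $L^2(Z)$, and we bound them using Cauchy–Schwarz and (2.1). When working at one place we display only the variable $L_v$.

## 3. No scarring on totally geodesic submanifolds

### 3.1. A commutator inequality

Fix $v\in\Sigma$ and an orthogonal decomposition $V_v=W\oplus W'$ with both summands nonzero. Let $r$ act by $1$ on $W$ and by $-1$ on $W'$. Call $L\in\mathcal L_v$ *inner* if $rL=L$. This means that $L=L_W\oplus L_{W'}$ with $L_W\subset W$ and $L_{W'}\subset W'$.

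Suppose that $\Lambda'$ preserves $W$. Let $\Pi$ be the projection of $L^2(Z)$ onto the functions supported where $L_v$ is inner.

**Proposition 3.1.** *For all $f\in L^2(Z)$ and $\lambda\in\mathbb R$,*
$$\|\Pi f\|\ll_N\|(1-\Pi)f\|+\|(T-\lambda)f\|.$$

Let $L$ be inner. Its neighbour along $\ell$ is inner exactly when $r\ell=\ell$. Call the neighbour *generic* if $\ell\not\perp r\ell$. Equivalently, the $W$-component of a generator of $\ell$ is anisotropic modulo $\varpi$.

There are $\asymp\Delta$ generic neighbours. Indeed, modulo $\varpi$ a positive proportion of the vectors in the smaller summand are anisotropic. The larger summand has dimension $b\ge3$, so it represents each nonzero value $\asymp q^{b-1}$ times.

If $L'$ is a generic neighbour of $L$, then $(L',rL')$ has type $(2)$. Every inner neighbour of $L'$ is a common neighbour of this pair. Hence:

$(*)$ *A generic neighbour of $L$ is not inner, and $L$ is its only inner neighbour.*

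Call an inner lattice $L$ a *parent* of $L''$ in either of two cases:

- $d(L,L'')=1$ and $L''$ is not inner;
- $d(L,L'')=2$, no common neighbour is inner, and some common neighbour is a generic neighbour of $L$.

**Lemma 3.2.** *Every lattice has at most nine parents.*

*Proof.* Let $L$ be a parent of $L''$, and put $B=(L+L'')/L$. The $\varpi$-torsion of $B$, viewed in $L/\varpi L$, contains no $r$-stable line. So $B$ meets both $W/L_W$ and $W'/L_{W'}$ trivially.

Put $J=L''\cap W$. It follows that $J\subset L_W$, so $J=L\cap L''\cap W$. Its dual $J^*$ in $W$ is then the projection of $L+L''$ to $W$, and $J^*/L_W\cong B$. Thus the discriminant module $\mathfrak D=J^*/J$ has length $2d(L,L'')$. The submodule $L_W/J$ is Lagrangian, meaning equal to its own orthogonal complement.

If $d(L,L'')=2$, a generic common neighbour gives $w\in L_W$ with $\langle w,w\rangle$ a unit and $w/\varpi\in J^*$. Then $w\notin J$, so $\varpi\mathfrak D\ne0$.

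We claim that $\mathfrak D$ has at most three Lagrangians. A module of length two has at most two. In length four, write $\mathfrak D$ as an orthogonal sum of cyclic modules. There are two possibilities.

- There is a unique largest summand, generated by $x$ of order $\varpi^e$ with $e\ge2$. Every isotropic element has $x$-coordinate divisible by $\varpi$. So every Lagrangian contains $\varpi^{e-1}x$, and we reduce to length two.
- $\mathfrak D\cong(\mathcal O/\varpi^2)^2$. A Lagrangian is $\varpi\mathfrak D$ or is generated by a primitive isotropic vector. By Hensel's lemma there are at most two of the latter kind.

Since $J$ depends only on $L''$, there are at most three choices of $L_W$. The same holds for $L_{W'}$. ∎

*Proof of Proposition 3.1.* Define $Uf(L')=\Delta^{-1/2}f(L)$ if $L'$ is a generic neighbour of an inner lattice $L$, and $Uf(L')=0$ otherwise. By $(*)$ this is well defined. We have
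$$U=(1-\Pi)U\Pi,\qquad\|Uf\|\asymp\|\Pi f\|,\qquad\|\Pi T(1-\Pi)\|\ll1,\tag{3.1}$$
the last bound by Lemma 3.2. The main step is the identity
$$TU=U^*U+UT\Pi+E,\qquad E=(1-\Pi)E\Pi,\quad\|E\|\ll1.\tag{3.2}$$

For $L$ inner, let $c(L,L'')$ be the number of generic neighbours of $L$ adjacent to $L''$. This is the kernel of $\Delta\,TU$. The diagonal $L''=L$ contributes $U^*U$. By $(*)$, every other $L''$ with $c(L,L'')>0$ is not inner. The kernel of $\Delta\,UT\Pi$ counts the paths $L,L_1,L''$ in which $L,L_1$ are inner and $L''$ is a generic neighbour of $L_1$. We compare the two kernels on pairs at distance two.

*Pairs with no inner common neighbour.* These contribute an operator $E_1$ with kernel $c/\Delta$, supported where $L$ is a parent of $L''$. There are $O(\Delta^2)$ two-step paths from $L$, and $O(\Delta^2/q)$ of them end in type $(1,1)$. So $\sum_{L''\ne L}c(L,L'')^2\ll\Delta^2$. Lemma 3.2 now gives $\|E_1\|\ll1$.

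*Pairs with an inner common neighbour $L_1$.* In type $(2)$ we have $c=0$. In type $(1,1)$, choose the basis of §2.1 so that $L_1$ lies along $e_1$. Then $re_1\equiv\pm e_1$ modulo $\varpi L$, so
$$\langle e_2+se_1,\,r(e_2+se_1)\rangle\equiv\langle e_2,re_2\rangle\pmod\varpi\qquad(s\in\mathcal O).$$
Also, $L''$ is the neighbour of $L_1$ along $e_2$. Hence $c=q$ if $L''$ is a generic neighbour of $L_1$, and $c=0$ otherwise.

These pairs therefore contribute an operator $E_2$, where $E_2f$ is supported on the generic neighbours $L''$ of inner lattices $L_1$ and
$$E_2f(L'')=\Delta^{-1}\sum_{L\text{ inner},\ d(L,L_1)=1}\Psi(\ell,\ell'')f(L).$$
Here $\ell,\ell''\subset L_1/\varpi L_1$ are the lines of $L,L''$. Let $\beta$ bound the norm of the block of $\Psi$ that occurs, and let $d_0$ bound the number of inner neighbours of an inner lattice. By (2.1),
$$\|E_2\|^2\le\Delta^{-2}\beta^2d_0.$$
If both summands have dimension at least two, we can take $d_0\ll q^{N-4}$ and $\beta^2\le q^N$. If one summand is a line, we can take $d_0\ll q^{N-3}$ and $\beta^2\le4q^{N-1}$. These are the two bounds of Lemma 2.1. In both cases $\|E_2\|\ll1$, which proves (3.2).

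Now put $f_0=\Pi f$, $f_1=f-f_0$ and $h=(T-\lambda)f$. By (3.2),
$$\langle h,Uf\rangle=\langle f,(T-\lambda)Uf\rangle=\|Uf\|^2+\langle f_1,U(T-\lambda)f_0\rangle+\langle f_1,Ef_0\rangle .$$
Since $U(T-\lambda)f_0=Uh-U\Pi Tf_1$, the bounds (3.1) give
$$\|f_0\|^2\ll\|h\|\,\|f_0\|+\|f_1\|\big(\|h\|+\|f_1\|+\|f_0\|\big).$$
The proposition follows. ∎

### 3.2. The global consequence

Call a totally geodesic subspace $S\subset\mathbb H^n$, possibly a point, *algebraic* if its linear span in $V\otimes\mathbb C$ is defined over $\overline{\mathbb Q}$. There are countably many such subspaces. They are stable under $\Lambda$ and under nonempty intersection. Put $G_S=\{g\in G:go\in S\}$.

**Proposition 3.3.** *Let $\mu$ be a weak-$*$ limit of measures $|\phi_j|^2dx$, for normalized Hecke eigenfunctions $\phi_j$. Then $\mu(\Gamma G_S)=0$ for every proper algebraic $S$.*

*Proof.* We use induction on dimension, as in [SS1]. Take a counterexample $S$ of least dimension, and let $\Lambda'$ be its stabilizer in $\Lambda$. Let $\nu$ be the pullback of $\mu$ to the cover $Z$, and put $Z_S=\Lambda'\backslash(G_S\times\mathcal L)$.

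The map $Z_S\to X$ is injective away from the points lying over $S\cap\gamma S$ with $\gamma\in\Lambda\smallsetminus\Lambda'$. By minimality these points form a $\nu$-null set. Hence $\nu(Z_S)\le1$.

The span $W$ of $S$ is nondegenerate and is defined over a finite extension of $F'$. Infinitely many $v\in\Sigma$ split completely in that extension. For almost all of them, $L_{0,v}$ is inner for the decomposition $W_v\oplus W_v^\perp$. Choose a finite set $\mathcal P$ of such places.

Let $I\subset Z_S$ be the set where $L_v$ is inner for all $v\in\mathcal P$. Let $O_v\subset Z_S$ be the set where this fails at $v$ and at no other place of $\mathcal P$. The sets $O_v$ are disjoint, and $\nu(I)\ge\mu(\Gamma G_S)$. We claim that
$$\nu(I)\ll_N\nu(O_v).\tag{3.3}$$

Apply Proposition 3.1 at $v$ to $\chi\phi_j$, where $\chi\in C_c(Z)$ is real and $\lambda$ is the $T$-eigenvalue of $\phi_j$. We have $(T-\lambda)(\chi\phi_j)=[T,\chi]\phi_j$. Letting $j\to\infty$ gives
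$$\int_{L_v\text{ inner}}\chi^2d\nu\ll\int_{L_v\text{ not inner}}\chi^2d\nu+\int_Z\sum_{z'\sim z}|\chi(z')-\chi(z)|^2d\nu(z),$$
where $\sim$ denotes adjacency at $v$. By dominated convergence this also holds when $\chi$ is the indicator of a compact set.

Let these compact sets increase to $I\cup O_v$. This set has finite measure and is closed under adjacency at $v$. So the last integral tends to zero by dominated convergence, which proves (3.3).

Summing (3.3) over $v$ gives $|\mathcal P|\,\mu(\Gamma G_S)\ll_N1$. This is a contradiction for large $\mathcal P$. ∎

## 4. A pointwise inequality

In this section $V$ is a quadratic space over the local field $k$. The first two lemmas are lattice versions of known identities for the norm function in the doubling method; compare [GPR] and Murase–Sugano [MS]. We include proofs.

**Lemma 4.1.** *Let $J\subset V$ be a finitely generated $\mathcal O$-module with $\langle J,J\rangle\subset\mathcal O$. For $L\in\mathcal L(V)$ put*
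$$L^J=J+\{x\in L:\langle x,J\rangle\subset\mathcal O\}.$$
*Then $L^J$ is self-dual, and for every self-dual $L_1\supset J$,*
$$d(L,L_1)=d(L,L^J)+d(L^J,L_1).$$

*Proof.* Write $J^\#=\{x\in V:\langle x,J\rangle\subset\mathcal O\}$ and $L_J=L\cap J^\#$. The dual of $L^J$ is $J^\#\cap(L+J)=L^J$. Next, $L\cap L^J=L_J\supset L\cap L_1$. Since $J\subset L_1$, we have $L^J/(L^J\cap L_1)\cong L_J/(L\cap L_1)$. Add lengths. ∎

Define a power series with coefficients in $\mathcal H(V)$ by
$$Z_V(t)f(L)=\sum_{L'}t^{d(L,L')}f(L').$$

**Lemma 4.2.** *Let $V$ have any dimension $N$, and put $m=\lfloor N/2\rfloor$ and $x=q^{(N-2)/2}t$. There is a polynomial $P_V(x)=\sum_{i=0}^{2m}p_ix^i$ over $\mathcal H(V)$, with $p_0=1$ and $p_{2m-i}=\pm p_i$, such that*
$$P_V(x)Z_V(t)=\prod_{i=0}^{m-1}(1-q^{2i}t^2).$$
*The sign is $+$ when $V$ is split.*

*Proof.* Suppose $V=(ku+ku')\oplus V'$ with $u,u'$ a hyperbolic pair, and put $\Delta=q^{N-2}$. Define the *level* $h(L)$ by
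$$L\cap ku=\varpi^{-h(L)}\mathcal Ou.$$
Let $\bar L\in\mathcal L(V')$ be the image of $L\cap u^\perp$ in $u^\perp/ku\cong V'$. The lattices of level zero with reduction $L_2$ are
$$L(L_2,b)=\mathcal Ou+\mathcal O\big(u'+b-\tfrac12\langle b,b\rangle u\big)+\{w-\langle w,b\rangle u:w\in L_2\},\qquad b\in V'/L_2.$$

Let $L_1\in\mathcal L(V')$ and $d=d(L_1,L_2)$, and let $b$ have order $\varpi^j$ modulo $L_1+L_2$. Filter by $ku\subset u^\perp\subset V$. In the three graded pieces, $L(L_1,0)\cap L(L_2,b)$ has colength $0$, $d+j$ and $j$ in $L(L_1,0)$.

For the last piece, the $u'$-coordinate must be divisible by $\varpi^j$. Conversely, choose $w\in L_2$ with $\varpi^jb+w\in L_1$. Taking norms shows that
$$\tfrac12\varpi^j\langle b,b\rangle+\langle w,b\rangle\in\varpi^{-j}\mathcal O.$$
Changing $w$ by an element of $L_1\cap L_2$ makes this quantity integral, so the coordinate $\varpi^j$ occurs.

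Thus the distance is $d+2j$. There are $q^d\Delta^j$ classes $b$ of order dividing $\varpi^j$, so
$$\sum_bt^{d(L(L_1,0),L(L_2,b))}=(qt)^d\,\frac{1-t^2}{1-x^2}.$$

Now take $f(L)=(z\Delta^{1/2})^{h(L)}f'(\bar L)$. For $J=\varpi^{-h}\mathcal Ou$, the map $L\mapsto L^J$ from level $h-j$ to level $h$ is $\Delta^j$-to-one. It preserves $\bar L$ and moves each lattice a distance $j$. By Lemma 4.1, including the other levels multiplies the same-level sum by
$$1+\sum_{j\ge1}(z^j+z^{-j})x^j=\frac{1-x^2}{(1-zx)(1-x/z)}.$$
So $Z_V(t)$ acts on $f$ by replacing $f'$ with
$$\frac{1-t^2}{(1-zx)(1-x/z)}\,Z_{V'}(qt)f'.$$

Iterating down to the anisotropic kernel computes the Satake transform of $Z_V(t)$. The Satake isomorphism [Sa] identifies $\mathcal H(V)$ with the Laurent polynomials in the $z_i$ that are invariant under permutations and inversions. Take $P_V$ to correspond to $\prod_i(1-z_ix)(1-x/z_i)$, multiplied by $1-x^2$ if the anisotropic kernel has dimension two. ∎

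From now on $V$ is split of dimension $N\ge5$, and $q$ is large in terms of $N$.

**Proposition 4.3.** *Let $J$ be a self-dual lattice in a nondegenerate subspace $W\subset V$ of dimension $a\ge2$. For every eigenfunction $f$ of $\mathcal H(V)$ and every self-dual $L\supset J$,*
$$|f(L)|\ll_N\sum_{j=1}^{N}\Delta^{-j/2}\sum_{\substack{(L')^J=L\\ d(L,L')=j}}|f(L')|.$$

*Proof.* For $L\supset J$, let $\rho_j(L)$ be $\Delta^{-j/2}$ times the sum of $f(L')$ over the lattices in the inner sum. Put $R(x)=\sum_{j\ge0}\rho_jx^j$, so that $\rho_0=f(L)$.

The lattices containing $J$ form a copy of $\mathcal L(W^\perp)$. On this set, Lemma 4.1 gives
$$Z_V(t)f=Z_{W^\perp}(t)R(x).$$

Let $P(x)=\sum e_ix^i$ be the eigenvalue of $P_V(x)$ on $f$, so $e_{2m-i}=e_i$. Put $e=\max|e_i|\ge1$ and $m'=\lfloor(N-a)/2\rfloor<m$. Apply $P_{W^\perp}(q^{-a/2}x)$ to the last identity, use Lemma 4.2 for both spaces, and evaluate at $L$. We get
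$$\sum_ib_ix^i=P(x)R(x)\prod_{i=m'}^{m-1}\big(1-q^{2i-N+2}x^2\big)^{-1},\tag{4.1}$$
where $b_i=q^{-ai/2}(p_i'f)(L)$ and the $p'_i$ are the coefficients of $P_{W^\perp}$. Their symmetry gives
$$b_i=0\quad(i>2m'),\qquad|b_i|=q^{-a(i-m')}|b_{2m'-i}|\quad(0\le i\le2m').\tag{4.2}$$

Define $\sum c_ix^i$ to be $P(x)$ for odd $N$, and $P(x)/(1-x^2)$ for even $N$. Every other factor of the product in (4.1) involves a negative power of $q$. So, with $\rho=\sum_{j=1}^{2m}|\rho_j|$,
$$b_i=c_i\rho_0+O\big(e(\rho+|\rho_0|/q)\big)\qquad(0\le i\le2m).$$
In particular $b_i\ll e(|\rho_0|+\rho)$. For $i\ge m>m'$, (4.2) improves this bound by a factor $1/q$. Therefore
$$|\rho_0|\max_{m\le i\le2m}|c_i|\ll e(\rho+|\rho_0|/q).\tag{4.3}$$

The linear map from palindromic coefficient vectors $(e_i)$ to $(c_m,\dots,c_{2m})$ is independent of $q$. We check that it is injective. This is clear for odd $N$. For even $N$, suppose $c_m=\dots=c_{2m}=0$. Then $e_i=c_i-c_{i-2}=0$ for $i\ge m+2$, and by symmetry $e_i=0$ for $i\le m-2$. Finally $0=c_m=e_m$ and $0=c_{m+1}=2e_{m+1}$.

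So the maximum in (4.3) is $\gg e$. For large $q$ we conclude that $|\rho_0|\ll\rho$. ∎

## 5. Positive entropy

Let $H$ generate $A$, with eigenvalues $1,-1,0,\dots,0$ in the standard representation. Let $B_\varepsilon$ be the open $\varepsilon$-ball about the identity of $G$. Consider the tube
$$\mathcal T=g_0M\{\exp(tH):|t|<1\}B_\varepsilon .$$

**Proposition 5.1.** *There is $c>0$ such that $\int_{\mathcal T}|\phi|^2\ll\varepsilon^c$ for all normalized Hecke eigenfunctions $\phi\in L^2(X)$ and $0<\varepsilon<1$, uniformly for $g_0$ in a compact set.*

*Proof.* We may assume $\varepsilon$ is small. Put $Q=\varepsilon^{-\theta}$ for a small constant $\theta>0$, and let $\mathcal P=\{v\in\Sigma:Q\le q_v\le2Q\}$.

Say that an element of $F'$ has *polynomial size* if its conjugates and its denominator are at most $Q^{O(1)}$. A nonzero element of polynomial size has absolute value at least $Q^{-O(1)}$. It is also a unit at all but $O(1)$ places of $\mathcal P$.

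*Step 1: the returns centralize a rational element.* This step follows the Diophantine arguments of [BL, SV2]. Let $\mathcal R$ consist of the $\gamma\in\Lambda$ such that:

- $\gamma\mathcal T\cap\mathcal T\ne\emptyset$;
- $\gamma L_0$ differs from $L_0$ at no more than two places, both in $\mathcal P$, and by distance at most $2N$ at each.

Fix an $F$-basis of $\mathfrak g=\operatorname{Lie}\mathbf G$. For $\gamma\in\mathcal R$ the entries of $\operatorname{Ad}\gamma$ have polynomial size, because $\gamma$ is bounded at every infinite place. With $\xi_0=\operatorname{Ad}(g_0)H$ we also have $\|(\operatorname{Ad}\gamma-1)\xi_0\|\ll\varepsilon$.

Let $\mathfrak z\subset\mathfrak g(F)$ be the common kernel of the maps $\operatorname{Ad}\gamma-1$ for $\gamma\in\mathcal R$. Choose a maximal linearly independent set among their rows. By Cramer's rule, $\mathfrak z$ is described by expressing some coordinates in terms of the others, with coefficients of polynomial size. For the same reason, $\xi_0$ lies within $\varepsilon Q^{O(1)}$ of $\mathfrak z\otimes_F\mathbb R$.

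Take $\theta$ small, and round the free coordinates to rationals with denominator about a large fixed power of $Q$. We obtain $\xi\in\mathfrak z$ of polynomial size with $\|\xi-\xi_0\|\le1/Q$. In particular, $\xi$ has a simple nonzero eigenvalue $s$ on $V\otimes\mathbb C$.

*Step 2: a splitting.* Let $\alpha$ be the minimal polynomial of $s^2$ over $F'$. The characteristic polynomial of $\xi$ is even or odd, and all conjugates of $\pm s$ over $F'$ are simple roots of it. So it factors as $\alpha(x^2)\beta(x)$, where $\alpha(x^2)$ is separable and coprime to $\beta$. Then $W=\ker\alpha(\xi^2)$ is nondegenerate, has dimension at least two, and has orthogonal complement $\ker\beta(\xi)$.

Both factors have coefficients of polynomial size. Discard $O(1)$ places from $\mathcal P$, so that at the remaining ones:

- $\xi$ preserves $L_{0,v}$;
- the discriminant of $\alpha(x^2)$ and its resultant with $\beta$ are units.

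Then $J_v=L_{0,v}\cap W_v$ is a self-dual orthogonal summand of $L_{0,v}$. It is free of rank one over $\mathcal O_v[x]/(\alpha(x^2))$, which is a product of unramified discrete valuation rings. Consequently:

$(**)$ *There are only $O(1)$ $\xi$-stable lattices between $\varpi^{2N}J_v$ and $\varpi^{-2N}J_v$.*

Let $\mathcal Y_v\subset\mathcal L_v$ consist of the lattices $J'\oplus L'$ with $J'\subset W_v$, $L'\subset W_v^\perp$ and $\xi J'\subset J'$. It contains $L_{0,v}$ and is preserved by $\mathcal R$.

*Step 3: disjointness.* Let $\mathcal F_v$ consist of the $L\in\mathcal L$ that agree with $L_0$ away from $v$ and satisfy
$$(L_v)^{J_v}=L_{0,v},\qquad1\le d(L_v,L_{0,v})\le N.$$
Let $\mathcal F_v'$ be the part where $L_v\in\mathcal Y_v$, and $\mathcal F''_v$ the rest. Since $(J'\oplus L')^{J_v}=J_v\oplus L'$, statement $(**)$ gives $|\mathcal F_v'|\ll1$. Proposition 4.3 and Cauchy–Schwarz now give
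$$|\phi(g,L_0)|^2\ll\sum_{L\in\mathcal F_v''}|\phi(g,L)|^2+Q^{2-N}\sum_{L\in\mathcal F_v'}|\phi(g,L)|^2.\tag{5.1}$$

Suppose $\gamma(g,L)=(g',L')$, with $\gamma\in\Lambda$, $g,g'\in\mathcal T$, $L\in\mathcal F_v$ and $L'\in\mathcal F_{v'}$. Then $\gamma\in\mathcal R$.

If $v\ne v'$, then $\gamma L_v=L_{0,v}$, so $L_v\in\mathcal Y_v$. Hence the images in $X$ of the sets $\mathcal T\times\mathcal F_v''$ are pairwise disjoint.

If $v=v'$, fix $(g',L')$. Then $\gamma L_0$ agrees with $L_0$ away from $v$, and at $v$ it equals $(L_v')^{\gamma J_v}$. By $(**)$ there are $O(1)$ possibilities for $\gamma J_v$, and hence for $\gamma L_0$. Each arises from $O(1)$ elements $\gamma$, because $\Gamma$ is discrete and $\mathcal T$ is bounded. So the map $\mathcal T\times\mathcal F_v\to X$ has bounded multiplicity.

Integrate (5.1) over $\mathcal T$ and sum over $v$. We obtain
$$|\mathcal P|\int_{\mathcal T}|\phi|^2\ll1+|\mathcal P|\,Q^{2-N}\ll1 .$$
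Since $|\mathcal P|\gg Q/\log Q$, the proposition follows. ∎

## 6. Proof of Theorem 2

We may assume $\mu\ne0$. Fix $v\in\Sigma$. Let $\Lambda_v\subset\Lambda$ be the subgroup fixing $L_0$ away from $v$, and put
$$X_v=\Lambda_v\backslash(G\times G_v),$$
so that $X=X_v/K_v$. Let $\tilde\mu$ be the $K_v$-invariant lift of $\mu$, normalized to be a probability measure.

We use the following case of the rank-one theorem of Einsiedler and Lindenstrauss [EL]; see also the statement in [SS2, §1.4].

**Measure classification.** *Let $\tilde\mu$ be an $A$-invariant probability measure on $X_v$. Assume that:*

1. *almost every $A$-ergodic component has positive entropy;*
2. *for almost every $x$, the stabilizer of $x$ in $M\times G_v$ is finite;*
3. *$\tilde\mu$ is $G_v$-recurrent: for every Borel set $B$ and almost every $x\in B$, the set $\{g\in G_v:xg\in B\}$ is unbounded.*

*Then $\tilde\mu$ is an average of homogeneous measures, each invariant under $A$ and under a connected semisimple subgroup of $G$ of real rank one.*

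**Condition 1.** The bound of Proposition 5.1 passes to $\mu$. A two-sided Bowen ball of length $t$ and small fixed radius lies in a tube with $\varepsilon\ll e^{-t}$, so its measure decays exponentially in $t$. This is the standard criterion for positive entropy on almost every ergodic component [L, §8; SV2, Theorem 6.4]. The property passes from the factor $X$ to $X_v$.

**Condition 2.** Suppose a nontrivial element of $M\times G_v$ fixes $\Lambda_v(g,g_v)$. Then a nontrivial $\gamma\in\Lambda_v$ fixes $go$. The fixed set of $\gamma$ is a proper algebraic subspace. By Proposition 3.3, the stabilizer is therefore almost surely trivial.

**Condition 3.** Pass to a subsequence along which the Hecke eigenvalues at $v$ converge, and let $P(x)$ be the limiting eigenvalue of $P_{V_v}(x)$. Write
$$P(x)^{-1}\prod_{i=0}^{m-1}\big(1-q^{2i-N+2}x^2\big)=\sum_{j\ge0}\alpha_jx^j .$$
The palindromic polynomial $P$ has a root in the closed unit disc, and any root at $\pm1$ has even multiplicity. In that disc the numerator has at most simple zeros at $\pm1$. So the quotient has a pole there, and $\sum|\alpha_j|^2=\infty$.

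By Lemma 4.2, summation over the sphere of radius $j$ has limiting eigenvalue $\Delta^{j/2}\alpha_j$. That sphere has $O(\Delta^j)$ elements. Apply Cauchy–Schwarz and pass to the limit as an inequality between measures. With $\operatorname{vol}K_v=1$, this gives
$$|\alpha_j|^2\tilde\mu(B)\ll\int_{d(gL_{0,v},L_{0,v})=j}\tilde\mu(Bg)\,dg$$
for all Borel sets $B$. Hence $\int_{G_v}\tilde\mu(Bg)\,dg=\infty$ whenever $\tilde\mu(B)>0$.

If recurrence failed, there would be a set $B$ of positive measure and a compact set $C\subset G_v$ such that $\{g:xg\in B\}\subset C$ for all $x\in B$. For every $x\in X_v$, the set $\{g:xg\in B\}$ would then have volume at most $\operatorname{vol}C$. By Fubini's theorem the integral would be finite, a contradiction.

**Conclusion.** It follows that $\mu$ is proportional to an average of probability measures on $X$, each invariant under a connected non-amenable closed subgroup containing $A$.

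Every connected non-amenable closed subgroup of $G$ preserves a totally geodesic subspace $S_0\cong\mathbb H^k$ with $k\ge2$, and is the product of $\mathrm{SO}(k,1)^\circ$ and a compact group [CG]. If it contains $A$, then $o\in S_0$ and $A\subset\mathrm{SO}(k,1)^\circ$.

Decompose each measure under this $\mathrm{SO}(k,1)^\circ$, which is generated by unipotent elements. By Ratner's theorem [Ra], each ergodic component is the invariant measure on a finite-volume orbit $\Gamma gH'$, where $H'\supset\mathrm{SO}(k,1)^\circ$ is closed and connected.

If $H'\ne G$, it preserves a proper subspace $S_0\ni o$ as above, and the orbit lies in $\Gamma G_S$ with $S=gS_0$. The group $\Gamma\cap gH'g^{-1}$ acts on $S$ as a lattice, so the fixed points of its loxodromic elements are dense in $\partial S$. These points are eigenlines, for simple eigenvalues, of matrices with algebraic entries. Thus $S$ is algebraic.

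By Proposition 3.3 and countability, the components with $H'\ne G$ have total weight zero. So $\mu$ is a multiple of Haar measure. ∎

## 7. Proof of Theorem 3

### 7.1. Heights

If $Y$ has a cusp, then $\mathbf G$ is isotropic, which forces $F=\mathbb Q$. We write $p=q$ for the places in $\Sigma$. The cusp corresponds to a rational parabolic subgroup $\mathbf P$, the stabilizer of an isotropic line $F'u\subset V$.

Take $\Lambda'=\Lambda\cap\mathbf P(\mathbb Q)$. View $\mathbb H^n$ as the hyperboloid in the standard representation. With the level $h$ from the proof of Lemma 4.2, define
$$\operatorname{ht}(g,L)=|\langle go,u\rangle|^{-1}\prod_{p\in\Sigma}p^{h(L_p)} .$$
An element $\gamma\in\Lambda'$ multiplies the factor at a place $w\in\Sigma\cup\{\infty\}$ by $|\delta(\gamma)|_w^{1/(N-2)}$. Here $\delta(\gamma)\in\mathbb Q^\times$ is the determinant of $\operatorname{Ad}\gamma$ on the nilradical of $\operatorname{Lie}\mathbf P$. It is a unit at the primes outside $\Sigma$. By the product formula, $\operatorname{ht}$ descends to $Z$.

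Let $\chi_y$ be multiplication by the indicator of $\{\operatorname{ht}>y\}$. For a normalized Hecke–Maass cusp form $\phi$, put
$$\mathfrak m(y)=\|\chi_y\phi\|^2_{L^2(Z)} .$$
Since $Y$ has finitely many cusps, $\Lambda'$ has finitely many orbits on $\mathcal L$. So $\{\operatorname{ht}>y\}$ is a finite union of cusp regions, including one for the given cusp. For fixed $y>0$ it maps to $X$ with bounded multiplicity.

Hence $\mathfrak m$ is finite and continuous, and $\mathfrak m(1)\ll1$. For each fixed $\phi$ it decays faster than any power of $y$. We must prove that $\mathfrak m(y)\ll_\epsilon y^{-1/2+\epsilon}$ uniformly in $\phi$.

Let $\mathfrak A_p$ be the von Neumann algebra on $L^2(Z)$ generated by the bounded invariant kernels of finite range on $\mathcal L_p$. These algebras commute for distinct $p$.

Say that $\Phi\in\mathfrak A_p$ has *degree $k$* if $\Phi\chi_y=\chi_{p^ky}\Phi$ for all $y>0$. This formula extends $\Phi$, compatibly with products, to functions such as $\phi$ that are square-integrable above every positive height.

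### 7.2. Relations at one prime

**Lemma 7.1.** *There is $\eta=\eta(N)>0$ such that for each $p\in\Sigma$ there are three relations*
$$\Theta_i\phi=\Phi_i\phi+\Phi_i'\phi\qquad(i=1,2,3)$$
*with the following properties. The operator $\Theta_i$ has degree $0$, $\Phi_i$ has degree $1$ or $2$, and $\Phi_i'$ is the sum of an operator of degree $-1$ and one of degree $-2$. All these operators lie in $\mathfrak A_p$ and have norm $O_N(1)$. Moreover,*
$$\max_i\|\Theta_if\|\ge\eta\|f\|\qquad\text{for all }f\in L^2(Z).$$

*Proof.* Let $\ell_u\subset L/pL$ be the line determined by $u$. The neighbour along $\ell_u$ is one level higher than $L$. The neighbours along the other lines orthogonal to $\ell_u$ have the same level as $L$. The remaining $\Delta$ neighbours are one level lower. Accordingly write
$$T=U+S+D,$$
with terms of degrees $-1,0,1$. Then $D=U^*$, $DU=1$ and $S=S^*$.

A step down followed by a horizontal step ends at a lattice $L''$ of type $(1,1)$ relative to $L$. Conversely, suppose $L''$ has type $(1,1)$ and is one level lower. Every plane contains a line orthogonal to $\ell_u$, so some common neighbour has the level of $L$. It must be the unique upper neighbour $L_1$ of $L''$. The other $q$ common neighbours have the level of $L''$.

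Levels in a pair of type $(1,1)$ differ by at most one. Therefore
$$T':=(q/\Delta)T_{(1,1)}=DS+S'+SU,$$
with $S'$ self-adjoint of degree zero.

The same description gives a formula for $K:=DS-SD$:
$$Kf(L)=\Delta^{-1}\sum_{L_1}\sum_{L''}\Psi(\ell,\ell'')f(L'').$$
Here $L_1$ runs over the horizontal neighbours of $L$, and $L''$ over the lower neighbours of $L_1$. The lines $\ell,\ell''\subset L_1/pL_1$ correspond to $L,L''$.

There are $O(q^{N-3})$ horizontal neighbours, and $L''$ determines $L_1$. By Cauchy–Schwarz in $L_1$, (2.1) and Lemma 2.1,
$$\|K\|^2\ll\Delta^{-2}q^{N-3}q^{N-1}=1.$$
The degree-zero part of $[T,T']=0$ reads
$$[S,S']=[S,UD]=K^*D-UK.$$

Let $\lambda,\lambda'$ be the eigenvalues of $T,T'$ on $\phi$. Define self-adjoint operators of degree zero by
$$B=\lambda-S,\qquad C=\lambda'-S'-SB.$$
Then $\|[B,C]\|=\|[S,S']\|\ll1$. The two eigenvalue equations become
$$B\phi=(D+U)\phi,\qquad C\phi=K\phi.\tag{7.1}$$
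Apply $B$ to the first equation, and use $[B,D+U]=K-K^*$ and the second equation. This gives
$$(B^2-C-1-UD)\phi=D^2\phi+(U^2-K^*)\phi.\tag{7.2}$$

For $R\ge1$ put $\omega(s)=(1+s^2/R^2)^{-1}$. This is the average of $(1\pm is/R)^{-1}$, so the resolvent identity gives $\|[\omega(B),C]\|\ll1/R$. Set
$$\Theta_1=\mathbf 1_{|B|>\eta},\qquad\Theta_2=\mathbf 1_{|C|>\eta},\qquad\Theta_3=\omega(C)\omega(B)(B^2-C-1-UD).$$
We have $\|\Theta_3\|\ll R^2$, because
$$\omega(C)\omega(B)C=C\omega(C)\omega(B)+\omega(C)[\omega(B),C].$$

The three relations follow on multiplying (7.1) and (7.2) on the left by $\Theta_1B^{-1}$, $\Theta_2C^{-1}$ and $\omega(C)\omega(B)$ respectively. These multipliers have norms at most $1/\eta$, $1/\eta$ and $1$.

Suppose $\|f\|=1$ and $\|\Theta_1f\|,\|\Theta_2f\|<\eta$. By the spectral theorem, the vectors
$$\omega(B)f-f,\qquad\omega(C)f-f,\qquad B^2\omega(B)f,\qquad C\omega(C)f$$
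all have norm $O_R(\eta)$. Hence
$$\langle\Theta_3f,f\rangle=-1-\|Df\|^2+O(1/R)+O_R(\eta).$$
Choose $R$ large and then $\eta$ small, both in terms of $N$. Then $\|\Theta_3f\|\ge\frac12\ge\eta$. ∎

### 7.3. Combining the primes

**Lemma 7.2.** *For every $y>0$ and every large $Q$ there is $k\in\{1,2\}$ such that*
$$\mathfrak m(y)^2\ll\mathfrak m\Big(\frac y{(2Q)^k}\Big)\Big(\frac{\log Q}Q\,\mathfrak m(y)+\mathfrak m(yQ^k)\Big)+\mathfrak m(y)\,\mathfrak m(yQ).$$

*Proof.* Put $f=\chi_y\phi$. For each $p\in\Sigma\cap[Q,2Q]$, choose a relation from Lemma 7.1 with $\|\Theta_if\|\ge\eta\|f\|$, and multiply it on the left by $\Theta_i^*$. We obtain a relation of the same form,
$$\Theta_p\phi=\Phi_p\phi+\Phi_p'\phi,\qquad\langle\Theta_pf,f\rangle\ge\eta^2\mathfrak m(y).$$
Keep a set $\mathcal P$ of $\gg Q/\log Q$ primes for which $\Phi_p$ has the same degree $k$.

Since $\Phi'_p$ has negative degrees, $\|\chi_z\Phi_p'\phi\|^2\ll\mathfrak m(zQ)$ for all $z>0$. Also, $\Phi_p^*f$ is supported above height $y/(2Q)^k$. Pairing the relations with $f$ and averaging therefore gives
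$$\mathfrak m(y)\ll\mathfrak m\Big(\frac y{(2Q)^k}\Big)^{1/2}\Big\|\frac1{|\mathcal P|}\sum_{p\in\mathcal P}\Phi_p^*f\Big\|+\big(\mathfrak m(y)\,\mathfrak m(yQ)\big)^{1/2}.$$

Expand the square of the norm. The diagonal contributes $O(\mathfrak m(y)/|\mathcal P|)$. For $p\ne p'$, commutativity gives
$$\langle\Phi_p^*f,\Phi_{p'}^*f\rangle=\langle\Phi_{p'}f,\Phi_pf\rangle .$$
Using the relation once more,
$$\Phi_pf=\chi_{yp^k}\Phi_p\phi=\chi_{yp^k}(\Theta_p-\Phi'_p)\phi .$$
This vector has squared norm $O(\mathfrak m(yQ^k))$, which bounds the off-diagonal terms. ∎

We finish by choosing an extremal height, in the spirit of [So]. Fix $0<\sigma<1/2$ and put
$$w(y)=y^\sigma\exp\big(-\sqrt{\log y}\big).$$
Let $y$ maximize $w\,\mathfrak m$ on $[1,\infty)$. The maximum exists because $\mathfrak m$ decays rapidly, and we may assume it is positive. Then
$$\mathfrak m(z)\le\mathfrak m(y)\,w(y)/w(z)\qquad(z\ge1).$$

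Suppose $y$ is large. Apply Lemma 7.2 with $Q=y^{1/4}$ and divide by $\mathfrak m(y)^2$:
$$1\ll\frac{w(y)}{w(y/Q^k)}\cdot\frac{\log Q}Q+\frac{w(y)^2}{w(y/Q^k)\,w(yQ^k)}+\frac{w(y)}{w(yQ)} .$$
The first term is at most $Q^{2\sigma-1}\log Q$, and the third is $Q^{-\sigma+o(1)}$. The second equals
$$\exp\Big(-\big(2-\sqrt{1-k/4}-\sqrt{1+k/4}\,\big)\sqrt{\log y}\Big).$$
All three tend to zero as $y\to\infty$.

So the maximizing $y$ is bounded independently of $\phi$, and $\sup w\,\mathfrak m\ll_\sigma\mathfrak m(1)\ll1$. Since $\sigma<1/2$ was arbitrary, Theorem 3 follows. This completes the proof of Theorem 1. ∎
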